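# An incompleteness theorem for homotopy and cubical type theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Homotopy type theory and cubical type theories are used as languages for homotopy theory on the strength of their semantics in ∞-toposes. We show that they are incomplete for this semantics, for a reason unrelated to Gödel's theorem. The statement that every diagram of groupoids over a finite poset has a homotopy colimit can be expressed by a single type, and it holds in every Grothendieck ∞-topos. We prove that it is not a theorem of homotopy type theory, nor of opaque cubical type theory with any consistent interval theory. It stays unprovable after adding propositional resizing and every sentence of higher-order arithmetic that is valid in Grothendieck toposes.

The countermodel is an elementary ∞-topos obtained by gluing two ultraproducts along a left exact functor. The key tool is an "acyclic resolution", which lets us assemble this functor from pieces that each have only finitely many coherences.

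## 1 Introduction

Homotopy type theory (HoTT) [24] and the cubical type theories [2, 9] serve as languages for *synthetic homotopy theory*. Types stand for spaces, and higher inductive types supply homotopy colimits such as pushouts. A theorem of HoTT is a theorem about spaces, and indeed about the objects of any Grothendieck ∞-topos [23].

One would like to know whether the available theorems depend on the choice of language. Cavallo and Sattler [7] show that a reversal can be added conservatively to an opaque cubical type theory with a self-dual interval theory, and Kraus [17] proposes a route to conservativity of cubical type theory over HoTT. Behind these comparisons lies a more basic question: if a statement can be made in these languages and holds in all ∞-toposes, can it be proved?

Gödel's theorem gives a negative answer, since a true consistency statement holds in every Grothendieck ∞-topos. But that gap is closed by an axiom about numbers and tells us nothing about homotopy theory. Familiar unprovable principles, such as Whitehead's principle or the axiom of choice, fail in some Grothendieck ∞-topos. Rasekh's non-standard models [20] are filter quotients, so they satisfy every sentence that holds in the ∞-toposes they are made from.

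It has long been suspected that something homotopical is missing. Structures with infinitely many coherences, such as semisimplicial types, have resisted definition in HoTT [1]. They become available in two-level type theory [3], in displayed type theory [16], or, according to a recent preprint [26], with one additional axiom. That problem concerns what can be *defined*. It leaves room for the hope that coherent diagrams are only a convenience, so that any finitary statement proved with their help has another proof without them. Rijke's join construction [21], which replaces the realization of a Čech nerve by iterated pushouts, is an encouraging example.

### 1.1 Contributions

We show that this hope fails, and that it fails for one of the first facts of homotopy theory.

#### 1.1.1 A true but unprovable statement

Let $P$ be a finite poset and $\Gamma$ a $P$-indexed diagram of groupoids, that is, of 1-types. Because 1-types form a (2,1)-category, such a diagram is specified by objects, maps, homotopies and one coherence law, uniformly in $P$. The homotopy colimits $X_Q = \operatorname{colim}_{p\in Q}\Gamma_p$, for down-closed $Q\subseteq P$, satisfy
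$$X_\emptyset=\emptyset,\qquad X_{\downarrow p}=\Gamma_p,\qquad X_{Q\cup Q'}=X_Q\sqcup_{X_{Q\cap Q'}}X_{Q'}.$$
The *finite colimit principle* $\mathsf{FC}$ says that a family $X$ with these properties merely exists. It asks only that $X$ be functorial in $Q$ to the same degree as $\Gamma$, so it is an ordinary closed type (Definition 6).

**Theorem 1.** *The principle $\mathsf{FC}$ holds in every Grothendieck ∞-topos. It is not provable in HoTT. It remains unprovable if we add, all at once, the constructs of opaque cubical type theory for a consistent interval theory, propositional resizing, and all sentences of higher-order arithmetic valid in Grothendieck toposes.*

The added axioms include all of true first-order arithmetic, so the obstruction is not proof-theoretic strength. Nor does it depend on how coherent diagrams might be encoded. Any treatment of them that includes diagrams of groupoids and provides finite left Kan extensions proves $\mathsf{FC}$, and so cannot be carried out in these theories.

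#### 1.1.2 An exotic elementary ∞-topos

A diagram of spaces $K$ on a poset $\Phi$ gives a left exact functor $E\mapsto \mathrm{Map}(K_\bullet,E)$ from spaces to presheaves on $\Phi$. Gluing along it gives a Grothendieck ∞-topos. The key fact is that less than a diagram is needed when the maps in $K$ are *epimorphisms* compatible with joins. The presheaf $\mathrm{Map}(K_\bullet,E)$ is then a sum of products of representables with spaces. Applying the functor to a $k$-dimensional diagram of spaces therefore uses only $k$ levels of coherence in $K$.

Acyclic maps are epimorphisms of spaces [13, 6], and the Kan–Thurston theorem [14] supplies enough of them to build such a $K$ that is coherent to level $k$ and obstructed beyond. In an ultraproduct over $k$, the resulting partial functors become an honest left exact functor. Gluing along it yields a model of type theory, in which the obstruction survives as a finite diagram of groupoids without a colimit.

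The idea that approximate structure becomes exact in an ultraproduct of ∞-categories is borrowed from Barthel, Schlank and Stapleton [4]. Gluing of univalent models is due to Shulman [22]. To interpret syntax we use the Yoneda embedding, as Cherradi does [8]. Two recent preprints [19, 25] prove the internal language conjecture for elementary ∞-toposes. We do not rely on them, but give a direct construction that also covers the cubical constructs.

### 1.2 Outline

In §2 we fix the type theories and the notion of elementary ∞-topos, and recall ultraproducts and gluing. In §3 we state $\mathsf{FC}$ and verify it in Grothendieck ∞-toposes. In §4 we interpret the type theories in any elementary ∞-topos. We construct acyclic resolutions in §5 and use them in §6 to define the partial functors. In §7 we glue and prove Theorem 1.

## 2 Type theories and models

We work in ZFC with a proper class of inaccessible cardinals. An ∞-category is a quasi-category [18]. Fix inaccessibles $\kappa_0<\kappa_1<\cdots<\kappa$, and write $\mathcal S$ for the ∞-category of $\kappa$-small spaces. We write $\mathrm{PSh}(\Phi)$ for $\mathcal S$-valued presheaves and $|Y|$ for the colimit of a presheaf $Y$. We regard spaces as constant presheaves.

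### 2.1 Type theories

By *HoTT* we mean Martin-Löf type theory with function extensionality and a cumulative hierarchy of univalent universes $\mathsf U_0:\mathsf U_1:\cdots$. Each universe is closed under unit, $\Sigma$ and $\Pi$ types with η-laws, identity types, the empty type, binary sums, $\mathbb N$, W-types and pushouts. Eliminators compute strictly on point constructors and up to an identity on path constructors. Propositional truncation $\|-\|$ is definable [21].

As in [3, §2.2], we treat this as a generalized algebraic theory. Every type has a level, types of level $j$ correspond to terms of $\mathsf U_j$, and the syntax is the initial model.

An *interval theory* [7, §3.1] is an algebraic theory with constants $0$ and $1$. We call it *consistent* if it has a model with $0\ne1$. The cartesian, distributive lattice and De Morgan theories are examples.

**Definition 2.** For a consistent interval theory $\Psi$, let $\mathbb T_\Psi$ be HoTT extended by:

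- (a) an interval with the operations of $\Psi$, and the cofibrations, filling operator, and path, glue and suspension types of opaque cubical type theory [7, §3.3], with each universe closed under these type formers;
- (b) propositional resizing;
- (c) as axioms, all sentences of higher-order Heyting arithmetic that are valid in every topos of presheaves on a finite poset.

The sentences in (c) are read with power sets $A\to\mathsf{Prop}$ and with truncated $\exists$ and $\vee$. They include all sentences valid in every Grothendieck topos.

### 2.2 Elementary ∞-toposes

**Definition 3.** An *elementary ∞-topos* is a locally cartesian closed ∞-category $\mathcal C$ with finite colimits and an increasing sequence of pullback-stable classes of *$j$-small* maps, $j\in\mathbb N$, such that:

- (a) the functor sending $Y$ to the space of $j$-small maps into $Y$ is represented by a $(j+1)$-small object $U_j$;
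- (b) monomorphisms are $0$-small, and $j$-small maps are closed under composition, diagonals, dependent products, and finite colimits in slices;
- (c) there is a $0$-small natural numbers object, and in each slice every endofunctor $X\mapsto\sum_{a:A}X^{B(a)}$ has an initial algebra, which is $j$-small if $A$ and $B$ are.

We do not require every map to be small. The initial algebras in (c) are stable under base change, because the right adjoint of base change lifts to algebras.

For a finite poset $\Phi$, the ∞-category $\mathrm{PSh}(\Phi)$ is an example, with the $j$-small maps those having levelwise $\kappa_j$-small fibers [18, §6.1.6]. There, *indexed* polynomial endofunctors also have initial algebras, small when their data are, obtained by transfinite iteration.

### 2.3 Ultraproducts and gluing

Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. The ultraproduct $\prod_{\mathcal U}\mathcal C_k$ of ∞-categories is formed levelwise on simplicial sets (cf. [4, §3]). A finite diagram in it is a germ of diagrams. Its mapping spaces are ultraproducts of mapping spaces, and a map in it is an equivalence exactly when almost all of its factors are.

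Each universal property above says that certain maps between finite limits of mapping spaces are equivalences. An ultraproduct of ∞-categories $\mathrm{PSh}(\Phi_k)$ is therefore an elementary ∞-topos with indexed initial algebras. Its small maps are the germs of small maps.

The *gluing* of a functor $F\colon\mathcal A\to\mathcal B$ is the comma ∞-category of triples $Z=(Z_o,\,Z_c,\,Z_c\to FZ_o)$. We call $Z_o\in\mathcal A$ the *open part* and $Z_c\in\mathcal B$ the *closed part*.

**Proposition 4.** *Let $\mathcal A$ and $\mathcal B$ be ultraproducts as above. Suppose $F\colon\mathcal A\to\mathcal B$ preserves finite limits and $j$-small maps for each $j$. Then its gluing is an elementary ∞-topos. Finite limits, finite colimits, smallness and the natural numbers object are all componentwise.*

*Proof.* Finite limits and colimits are componentwise. The slice over $Y$ is the gluing of the left exact functor $\mathcal A_{/Y_o}\to\mathcal B_{/Y_c}$ given by $E\mapsto FE\times_{FY_o}Y_c$. It therefore suffices to construct exponentials and initial algebras in a gluing of slices. The exponential is
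$$(Z^X)_o=Z_o^{X_o},\qquad (Z^X)_c=Z_c^{X_c}\times_{(FZ_o)^{X_c}}F(Z_o^{X_o}).$$
This also gives (b).

For (a), let $\tilde U\to U$ be the universal $j$-small map of $\mathcal A$ and let $U'$ be the $j$-th universe of $\mathcal B$. A $j$-small map $X\to Y$ consists of $j$-small maps $X_o\to Y_o$ and $X_c\to FX_o\times_{FY_o}Y_c$. The first is classified by a map $Y_o\to U$, and the second then by a map $F\tilde U\times_{FU}Y_c\to U'$. So $U_j$ has open part $U$, and its closed part is the exponential $(U')^{F\tilde U}$ over $FU$.

For (c), take $(\mathbb N,\mathbb N,\mathbb N\to F\mathbb N)$, where the last map preserves zero and successor. An algebra map from it to $Z$ is an algebra map $\mathbb N\to Z_o$ together with a point in a fiber of $\mathrm{Alg}(\mathbb N,Z_c)\to\mathrm{Alg}(\mathbb N,FZ_o)$. Both choices are contractible.

Finally let $T(X)=\sum_{a:A}X^{B(a)}$, and let $W_o$ be the initial algebra of its open part. By the formula for exponentials, $X_c\mapsto (TX)_c$ restricted to objects with open part $W_o$ is an indexed polynomial endofunctor of $\mathcal B_{/FW_o}$. Let $W_c$ be its initial algebra. An algebra map $W\to Z$ is an algebra map $W_o\to Z_o$ together with an algebra map $W_c\to Z_c\times_{FZ_o}FW_o$. Again both choices are contractible. ∎

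## 3 Finite colimits

Finite posets are coded by natural numbers. The poset $\mathrm{Down}(P)$ of down-closed subsets of $P$, and its sets of chains, are computed by primitive recursion.

**Definition 5.** For a finite poset $D$, the type $\mathsf{Diag}(D)$ of *3-diagrams* has the following components:

- types $X_a:\mathsf U_0$ for $a\in D$;
- maps $X_{ab}:X_a\to X_b$ for $a<b$;
- identities $X_{abc}:X_{bc}\circ X_{ab}=X_{ac}$ for $a<b<c$;
- for $a<b<c<d$, an identification of the two resulting identities $X_{cd}\circ X_{bc}\circ X_{ab}=X_{ad}$.

Semantically, a 3-diagram in an ∞-category is a map from the 3-skeleton $\mathrm{sk}_3D$ of the nerve of $D$. It can be evaluated on any square or cube in $D$. If the mapping spaces of the target are 1-truncated, then it extends essentially uniquely to a functor, because the fillers for higher simplices form contractible spaces.

**Definition 6.** A *colimit system* for $\Gamma:\mathsf{Diag}(P)$ is an $X:\mathsf{Diag}(\mathrm{Down}(P))$ such that:

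- (a) the restriction of $X$ along $p\mapsto{\downarrow}p$ is identified with $\Gamma$;
- (b) $X_\emptyset$ is empty;
- (c) for incomparable $Q$ and $Q'$, the square that $X$ assigns to $Q\cap Q'\subset Q,Q'\subset Q\cup Q'$ is a pushout.

Writing $\mathsf{Colim}(\Gamma)$ for the type of colimit systems, we set
$$\mathsf{FC}:=\prod_{P}\ \prod_{\Gamma:\mathsf{Diag}(P)}\Big(\prod_{p:P}\text{is-1-type}(\Gamma_p)\Big)\to\|\mathsf{Colim}(\Gamma)\|.$$

Every down-set is empty, principal, or the union of two incomparable smaller down-sets. We call induction along this trichotomy *Mayer–Vietoris induction*.

**Lemma 7.** *A functor $X$ from $\mathrm{Down}(P)$ to a finitely cocomplete ∞-category satisfies (b) and (c) if and only if it is the left Kan extension of its restriction to $P$.*

*Proof.* The left Kan extension is $Q\mapsto\operatorname{colim}_{p\in Q}X_{\downarrow p}$. It satisfies (b) and (c), since the nerve of $Q\cup Q'$ is the union of the nerves of $Q$ and $Q'$. If $X$ satisfies (b) and (c), the comparison map is an equivalence by Mayer–Vietoris induction. ∎

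**Proposition 8.** *$\mathsf{FC}$ holds in every Grothendieck ∞-topos, with the interpretation of [23].*

*Proof.* The natural numbers object is the coproduct of its numerals, so we may fix $P$. In any context, $\Gamma$ is a 3-diagram of small 1-truncated objects in a slice, so it extends to a functor. Its left Kan extension has small values and is a colimit system by Lemma 7. ∎

## 4 The representable interpretation

Fix an elementary ∞-topos $\mathcal C$, regarded as small in a larger universe, and a bound $\ell$ on the levels of types. We interpret the corresponding fragment of type theory by presheaves on $\mathcal C$ that are fiberwise representable. The result is Theorem 15.

### 4.1 Universes

Let $\mathcal E$ be the category of simplicial presheaves on a simplicial category presenting $\mathcal C$, with the injective model structure. It is a presheaf topos.

Shulman [23] proves that it is a *type-theoretic model topos*. In particular it is a right proper simplicial model category, its cofibrations are the monomorphisms, and dependent products along fibrations preserve fibrations. Moreover, its fibrations are the maps admitting a certain kind of structure. This structure is *locally representable*, meaning that the structures on pullbacks of a map are classified by an object over its base. It is also *relatively acyclic*, meaning that a structure given on the restriction of a fibration to a subobject extends to the whole fibration.

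Choose sufficiently large inaccessibles $\lambda_0<\lambda_1<\cdots$. Form the Hofmann–Streicher universe on the skeletal category of cardinals below $\lambda_j$, and let $V_j$ classify fibration structures on its generic family. Then:

- $V_j$ classifies the fibrations with $\lambda_j$-small fibers;
- $V_j\subseteq V_{j+1}$ consists of exactly the points with $\lambda_j$-small fibers;
- a classifying map given on a subobject can always be extended (*realignment*).

Realignment implies that $V_j$ is fibrant and univalent, by the argument of [23, §5]. We take $\lambda_{j+1}$ larger than the size of $V_j$.

The Yoneda embedding $y$ is fully faithful and preserves finite limits and dependent products. The image of the universal $j$-small map is therefore classified by a homotopy monomorphism $yU_j\to V_j$. Let $R_j\subseteq V_j$ be the levelwise union of the components that it hits. The inclusion has unique lifts against trivial cofibrations, so $R_j$ is fibrant. We have $R_j\simeq yU_j$ and $R_j\subseteq R_{j+1}$.

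**Component 9 (sorts).** Contexts are the objects of $\mathcal E$. A type of level $j$ in context $\Delta$ is a map $\Delta\to R_j$, and its terms are the sections of the associated fibration. Thus a type of level $j$ is a $\lambda_j$-small fibration whose pullback to each representable is equivalent to the image of a $j$-small map.

The premises of each rule are classified by an object of $\mathcal E$, its *generic context*, built from $R_\ell$. Interpreting a rule once, in its generic context, makes it stable under substitution. For the rules of HoTT, the generic contexts are equivalent to representables.

Cumulativity needs no further choices. Whenever a type is $\lambda_j$-small and fiberwise equivalent to a $j$-small map, its classifying map lands in $R_j$.

**Component 10 ($\Sigma$, $\Pi$, identities, universes).** We interpret unit, $\Sigma$, $\Pi$ and identity types as in [23]. They preserve levels by Definition 3(b). We interpret $\mathsf U_j$ by $R_j$, which has level $j+1$. Function extensionality and univalence are inherited from $\mathcal E$ and $V_j$. Resizing holds because all monomorphisms of $\mathcal C$ are $0$-small.

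### 4.2 Inductive types

The Yoneda embedding does not preserve colimits or initial algebras. Their images can only be eliminated into representable types, and only up to homotopy. The next lemma restores the strict computation rules. It freely adds extensions of partial elements, a device familiar from the sheaf models of Coquand, Ruch and Sattler [11].

**Lemma 11.** *Let $T$ be a polynomial endofunctor of $\mathcal E/\Theta$ and $D$ a $T$-algebra. There are a $T$-algebra $c\colon TH\to H$ and an algebra map $H\to D$ with the following properties.*

- *(a) $H\to D$ is a trivial fibration, and $c$ is a monomorphism.*
- *(b) $H$ is $\lambda_j$-small over any part of $\Theta$ where $D$ and the data of $T$ are.*
- *(c) After any base change, let $d\colon TQ\to Q$ be an algebra and $Q\to H$ an algebra map that is a fibration. If it has a section $f$ with a homotopy $d\circ Tf\sim f\circ c$ over $H$, then it has a section that is strictly an algebra map.*

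*Proof.* For $X\to D$, let $X^+=\sum_{x:D}\sum_{\varphi:\Omega}(X_x)^{\varphi}$ be the object of partial elements over $D$. The unit $X\to X^+$ is a monomorphism, and $X^+\to D$ lifts against all monomorphisms.

The endofunctor $X\mapsto(TX)^+$ of $\mathcal E/D$ is polynomial. It therefore has an initial algebra $H\cong(TH)^+$, stable under base change [12]. This algebra is a presheaf of well-founded trees, which gives (b). Taking $c$ to be the unit $TH\to(TH)^+\cong H$ gives (a).

For (c), let $Q'$ consist of the points of $Q$ equipped with a path, within their fiber over $H$, to the value of $f$. Then $Q'\to H$ is a trivial fibration. Given an element of $TQ'$, apply $d$ to its paths pointwise and compose with the given homotopy. This makes $Q'$ a $T$-algebra and $Q'\to Q$ an algebra map.

Since $Q'\to H$ is a trivial fibration, the structure map extends along $TQ'\rightarrowtail(TQ')^+$, over $(TH)^+\cong H$. Initiality now gives a section $H\to Q'$ commuting with these extended structures, and hence with the $T$-algebra structures. Compose it with $Q'\to Q$. ∎

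**Component 12 ($\mathbb N$ and W-types).** Let $T$ be the polynomial functor given by the constructors, over the generic context $\Theta$ of parameters. Present the initial algebra of $\mathcal C$ by a $\lambda_0$-small fibration $D\to\Theta$ with a strict $T$-algebra structure. Interpret the type by the $H$ of Lemma 11. It has the right level by Lemma 11(b) and Definition 3(c).

In the generic context of the eliminator, the motive and methods form an algebra fibration $Q\to H$ between objects equivalent to representables. By initiality, the spaces of homotopy algebra maps $H\to Q$ and $H\to H$ are contractible. So is the fiber over the identity of the map between them. A point of that fiber is the hypothesis of Lemma 11(c), which yields the eliminator with its strict computation rules.

**Component 13 (finite colimits).** Consider the generic span $A\leftarrow C\to B$. Present its pushout in $\mathcal C$ by a $\lambda_0$-small fibration $D$ with a cocone. Apply Lemma 11 to the constant functor $A+B$, and lift the path constructor along $H\to D$.

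For the generic motive $M$ over $H$, consider the object of triples $(f,m,\beta)$. Here $f:\prod_HM$, the term $m$ is a method for the path constructor with endpoints given by $f$, and $\beta$ identifies $m$ with the action of $f$ on that constructor. Send such a triple to the methods $(f|_A,f|_B,m)$. This map is a fibration because $A+B\to H$ is a monomorphism. It is a weak equivalence by the universal property of the pushout in slices of $\mathcal C$. A section of it is exactly an eliminator with the required computation rules.

Binary sums and the empty type are treated in the same way, without $m$ and $\beta$.

### 4.3 The cubical constructs

We follow the simplicial model of opaque cubical type theory described by Coquand, Huber and Sattler [10], but with a different interval.

**Component 14 (cubical constructs).** Choose a small model of $\Psi$ with $0\neq1$, and let $\mathbb I$ be the constant presheaf at the codiscrete simplicial set on it. This is a weakly contractible model of $\Psi$ with disjoint endpoints. We interpret cofibrations by the subobject classifier. Unions of subobjects are pushouts, which gives the eliminators for disjunction.

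A filling problem is a lifting problem for a fibration over $\Delta\times\mathbb I$. The given data live on the union of $\Delta'\times\mathbb I$, for a subobject $\Delta'\subseteq\Delta$, with the graph of a map $\Delta\to\mathbb I$. The inclusion of this union is a trivial cofibration, so we can choose a filler in the generic context.

Path types are objects of sections over $\mathbb I$ with prescribed endpoints. They are fibrations since $\{0,1\}\to\mathbb I$ is a monomorphism. They are equivalent to identity types since $\mathbb I$ is contractible.

Given a type $A$ and an equivalence $e\colon A'\to A$ defined over $\Delta'$, the glue type consists of the elements $a$ of $A$ together with, over $\Delta'$, a strict preimage of $a$ under $e$. This is a fibration, and its projection to $A$ is a weak equivalence. That is the content of the usual proof of the equivalence extension property [15, Theorem 3.4.1], [23, §5]. Realignment makes its code strictly equal to $A'$ over $\Delta'$.

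Path and glue types are $\lambda_j$-small and equivalent to types of level $j$ whenever their inputs have level $j$, so they preserve levels. Finally, a suspension is the pushout of $1\leftarrow A\to1$, with its rules transported along the equivalence between path types and identity types.

In summary:

**Theorem 15.** *For every elementary ∞-topos $\mathcal C$ and every $\ell$, the fragment of levels at most $\ell$ of HoTT, extended by (a) and (b) of Definition 2, has a model. Its closed types present objects of $\mathcal C$, and the type formers of HoTT are interpreted by their counterparts in $\mathcal C$.*

## 5 Acyclic resolutions

A space is *acyclic* if it has the integral homology of a point, and a map is *acyclic* if its homotopy fibers are. Acyclic maps are homology equivalences and are closed under composition and pullback.

**Lemma 16.** *A pullback square of two acyclic maps is a pushout. An acyclic map $A\to A'$ is an epimorphism: $\mathrm{Map}(A',E)\to\mathrm{Map}(A,E)$ is an inclusion of components for all $E$.*

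*Proof.* The map from the pushout to the common codomain has as fibers the joins of two acyclic spaces. The codiagonal $A'\sqcup_AA'\to A'$ has as fibers the suspensions of acyclic spaces. All of these are simply connected and acyclic, hence contractible. ∎

Call a map of 1-types *faithful* if it is injective on all fundamental groups. We use three classical facts.

**Proposition 17.**

- *(a) Every connected space receives an acyclic map from a connected 1-type [14].*
- *(b) Every group embeds in an acyclic group [14, 5].*
- *(c) A pushout of 1-types along two faithful maps is a 1-type, and its two inclusions are faithful [27, §1.B].*

These constructions preserve $\kappa_0$-smallness, and all spaces in this section are $\kappa_0$-small.

Fix $k\ge4$ and put $d=k+2$. Let $\Phi_0$ be the poset of nonempty subsets of $\Lambda=\{0,\dots,d\}$, and let $\partial=\Phi_0\setminus\{\Lambda\}$. Let $\Phi$ be $\Phi_0$ with a new top element $\infty$. It has binary joins. Define $\mathcal G\colon\Phi\to\mathcal S$ by
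$$\mathcal G_p=\Delta^p\quad(p\in\partial),\qquad\mathcal G_\Lambda=\partial\Delta^\Lambda\simeq S^{d-1},\qquad\mathcal G_\infty=1,$$
with the inclusions of faces as transition maps. All values of $\mathcal G$ are $k$-connected, and $\operatorname{colim}_\partial\mathcal G\simeq\mathcal G_\Lambda$.

**Proposition 18.** *There are a diagram $B\colon\Phi\to\mathcal S$ of connected 1-types with $B_\infty=1$ and a map $B\to\mathcal G$ with the following property. Given $g\in\mathcal G_r$, write $K_p$ for the fiber of $B_p\to\mathcal G_p$ over the image of $g$, for $p\geq r$. Then for all $p,q\ge r$:*

- *(a) $K_r$ is acyclic and $K_r\to K_p$ is an epimorphism;*
- *(b) $K_{p\vee q}$ is the pushout of $K_p\leftarrow K_r\to K_q$.*

*Proof.* We construct $B$ from the top down, so that each relative matching map
$$B_p\longrightarrow M_p:=\mathcal G_p\times_{\lim_{q>p}\mathcal G_q}\lim_{q>p}B_q$$
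is acyclic. For up-closed sets $R'\subseteq R$ on which this has been done, the map
$$\lim\nolimits_RB\longrightarrow\lim\nolimits_{R'}B\times_{\lim_{R'}\mathcal G}\lim\nolimits_R\mathcal G\tag{1}$$
is acyclic. Indeed, adding one element at a time exhibits it as a composite of pullbacks of relative matching maps.

Taking $R=\{q>p\}$ and $R'=\emptyset$ shows that $M_p\to\mathcal G_p$ is acyclic. So $M_p$ is connected, and Proposition 17(a) provides $B_p$.

Now take $R={\uparrow}r$ in (1) and pass to fibers over $g$. The choices $R'=\emptyset$ and $R'={\uparrow}p$ give (a). The choice $R'={\uparrow}p\cup{\uparrow}q$ shows that $K_r\to K_p\times_{K_{p\vee q}}K_q$ is acyclic, hence an epimorphism. The pullback square is a pushout by Lemma 16, and precomposing a span with an epimorphism does not change its pushout. This gives (b). ∎

A colimit system is only coherent up to dimension three, so it need not consist of the true colimits. We will control it with a second resolution, whose colimits are themselves 1-types.

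**Proposition 19.** *There is a diagram $B^\sharp\colon\Phi_0\to\mathcal S$ with a levelwise acyclic map $B^\sharp\to B|_{\Phi_0}$, such that $\operatorname{colim}_QB^\sharp$ is a 1-type for every down-set $Q\subseteq\Phi_0$.*

*Proof.* We work from the bottom up, also ensuring that inclusions of down-sets induce faithful maps. At $p$, the space $L_p=\operatorname{colim}_{q<p}B^\sharp_q$ is a 1-type. By Proposition 17(b), it has a faithful map to an acyclic 1-type $A$. Put $B^\sharp_p=B_p\times A$, with the resulting faithful map from $L_p$.

Adjoining a maximal element $p$ to a down-set $Q$ changes the colimit by the pushout of
$$\operatorname{colim}_QB^\sharp\leftarrow L_p\to B^\sharp_p.$$
The claims follow from Proposition 17(c), by induction on the size of the down-set. ∎

## 6 A functor with finitely many coherences

We keep the notation of §5. A section of $\mathcal G$ would turn the fibers $K_p$ into a diagram on $\Phi$. There is no such section, since it would make the equivalence $\operatorname{colim}_\partial\mathcal G\simeq\mathcal G_\Lambda$ null-homotopic. We show that the functor $\mathrm{Map}(K_\bullet,-)$ nevertheless exists in dimensions up to $k$.

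### 6.1 Approximating the ∞-category of spaces

Let $\mathcal S_k$ be obtained from $\mathrm{sk}_k\mathcal S$ by freely filling inner horns of dimension greater than $k$. This adds no simplices of dimension less than $k$, and horns of dimension at most $k$ already have fillers. So $\mathcal S_k$ is an ∞-category.

The inclusion of the skeleton extends to a functor $\mathcal S_k\to\mathcal S$, which is bijective on simplices of dimension less than $k$. We use it to restrict functors on $\mathcal S$ to $\mathcal S_k$.

**Lemma 20.** *Let $C$ be a set-valued functor on $\mathcal S_k$, and let $G\to C$ be a natural transformation with $k$-connected fibers. Then it has a natural section, unique up to homotopy.*

*Proof.* Since $\mathrm{sk}_k\mathcal S\to\mathcal S_k$ is inner anodyne, we may restrict to $\mathrm{sk}_k\mathcal S$. The space of sections is then the limit of the fibers over the simplicial set of elements of $C$, which has dimension at most $k$. A limit of $k$-connected spaces over such a simplicial set is nonempty and connected, by induction on skeleta. ∎

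### 6.2 The functor

Let $\pi\colon\mathcal D\to\Phi$ be the left fibration classified by $\mathcal G$, with objects $(p,g)$ for $g\in\mathcal G_p$. The fibers of $B\to\mathcal G$ form a functor $K\colon\mathcal D\to\mathcal S$. Define
$$\tilde F\colon\mathcal S\to\mathrm{PSh}(\mathcal D),\qquad\tilde F(E)(p,g)=\mathrm{Map}(K_{p,g},E).$$
The fibers of $\pi$ are simply connected, so $\Phi$ is the homotopy category of $\mathcal D$. Hence $\pi_0\tilde F(E)=\pi^*\Pi(E)$ for a presheaf of sets $\Pi(E)$ on $\Phi$, naturally in $E$.

**Lemma 21.** *The presheaf $\Pi(E)$ is a coproduct of representables.*

*Proof.* By Proposition 18(b), elements over $p$ and $q$ with a common restriction have a common extension over $p\vee q$. Since $\Phi$ is finite, every element therefore extends to a unique maximal element. A maximal element over $p$ generates a copy of the representable $y(p)$, and these copies partition $\Pi(E)$. ∎

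Taking colimits gives three functors $\mathcal S\to\mathcal S$ and natural maps
$$H(E):=|\tilde F(E)|\longrightarrow G(E):=|\pi^*\Pi(E)|\longrightarrow C(E):=|\Pi(E)|.$$
By Lemma 21, $C(E)$ is a set. The fiber of $G(E)\to C(E)$ at a summand $y(p)$ is $\operatorname{colim}_{\downarrow p}\mathcal G=\mathcal G_p$, which is $k$-connected.

By Proposition 18(a), the restriction maps of $\tilde F(E)$ are inclusions of components. So $\tilde F(E)\to\pi^*\Pi(E)$ is a cartesian transformation, and descent [18, §6.1.3] gives
$$\tilde F(E)\simeq\pi^*\Pi(E)\times_{G(E)}H(E),\tag{2}$$
naturally in $E$.

**Definition 22.** Choose a section $s\colon C\to G$ over $\mathcal S_k$ by Lemma 20. Define $F_k\colon\mathcal S_k\to\mathrm{PSh}(\Phi)$ by
$$F_k(E)=\Pi(E)\times_{G(E)}H(E),$$
where the pullback is taken along $\Pi(E)\to C(E)\xrightarrow{s}G(E)$.

We write $\mathbb Z[X]$ for the singular chains of $X$, as an object of the derived ∞-category of $\mathbb Z$.

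**Proposition 23.** *The following hold naturally in $E\in\mathcal S_k$.*

- *(a) For each $(p,g)\in\mathcal D$, we have $F_k(E)(p)\simeq\mathrm{Map}(K_{p,g},E)$.*
- *(b) If $E$ is a 1-type, then $F_k(E)\simeq\mathrm{Map}(B_\bullet,E)$ in $\mathrm{PSh}(\Phi)$.*
- *(c) There is a map $\rho\colon\mathbb Z[|F_kE|]\to\mathbb Z[E]$ which, on $H_0$, sends classes of points to classes of points.*

*Proof.* (a) By (2), both sides are pullbacks of $H\to G$ along natural maps $\Pi(-)(p)\to G$. One map comes from $s$ and the other from $g$. Both lift the canonical map to $C$, so they are homotopic by Lemma 20.

(b) The map $K_{p,g}\to B_p$ has simply connected fibers $\Omega\mathcal G_p$. So for a 1-type $E$ we have $\tilde F(E)\simeq\pi^*Y$, where $Y=\mathrm{Map}(B_\bullet,E)$. Descent gives $Y\simeq\Pi(E)\times_{C(E)}|Y|$. Pulling back along $\pi$ and taking colimits gives $H(E)\simeq G(E)\times_{C(E)}|Y|$. Since $s$ is a section, it follows that $F_k(E)\simeq\Pi(E)\times_{C(E)}|Y|\simeq Y$.

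(c) The space $H(E)$ is the classifying space of the ∞-category of pairs $(\delta\in\mathcal D,\ K_\delta\to E)$. Let $H'(E)$ be the colimit of $K_\delta$ over this ∞-category. There is a natural span $H(E)\leftarrow H'(E)\to E$. Its left leg is a homology equivalence because each $K_\delta$ is acyclic. The projection $F_k(E)\to H(E)$ gives a map $|F_kE|\to H(E)$, and we take $\rho$ to be
$$\mathbb Z[|F_kE|]\to\mathbb Z[H(E)]\simeq\mathbb Z[H'(E)]\to\mathbb Z[E].\qquad∎$$

### 6.3 A diagram without a colimit

Let $\mathcal C_k$ be the gluing of $F_k$. For $Z\in\mathcal C_k$, Proposition 23(c) gives a natural *specialization map*
$$\rho_Z\colon\mathbb Z[|Z_c|]\to\mathbb Z[Z_o].$$

Let $P_k=\Phi_0\times\{0<1\}$. Define a $P_k$-diagram in the gluing of $\mathrm{Map}(B_\bullet,-)$ by
$$(p,0)\mapsto(B^\sharp_p,\ \emptyset),\qquad(p,1)\mapsto(B_p,\ y(p)).$$
The structure map $y(p)\to\mathrm{Map}(B_\bullet,B_p)$ corresponds to the identity of $B_p$. All open parts are 1-types, so by Proposition 23(b) this diagram yields a 3-diagram $\Gamma_k$ in $\mathcal C_k$.

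**Proposition 24.** *No 3-diagram $X$ on $\mathrm{Down}(P_k)$ in $\mathcal C_k$ restricts to $\Gamma_k$ and satisfies (b) and (c) of Definition 6 in both its open and its closed part.*

*Proof.* Suppose $X$ is such a diagram. For a down-set $Q\subseteq\Phi_0$, put $X^0_Q=X_{Q\times\{0\}}$ and $X^1_Q=X_{Q\times\{0,1\}}$. These are colimit systems for the two layers of $\Gamma_k$.

*Step 1: $(X^0_\partial)_o\to B^\sharp_\Lambda$ is a homology equivalence.* The 1-truncation of $(X^0)_o$ extends to a functor from $\mathrm{Down}(\Phi_0)$ to 1-types. By Lemma 7, it is the left Kan extension of $B^\sharp$ in 1-types. By Proposition 19, that is $Q\mapsto\operatorname{colim}_QB^\sharp$, which sends unions to pushouts of spaces. Mayer–Vietoris induction shows that the truncation maps
$$(X^0_Q)_o\to\operatorname{colim}_QB^\sharp$$
are equivalences. So the map in question is the canonical map $\operatorname{colim}_\partial B^\sharp\to B^\sharp_\Lambda$. This is a homology equivalence, because $B^\sharp\to\mathcal G$ is levelwise acyclic and $\operatorname{colim}_\partial\mathcal G\simeq\mathcal G_\Lambda$.

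*Step 2: $(X^1_\partial)_o\to B_\Lambda$ is a homology equivalence.* The maps $(X^0_Q)_o\to(X^1_Q)_o$ are homology equivalences for principal $Q$. For a union, $X$ provides a cube, that is, a map of pushout squares. So these maps are homology equivalences for all $Q$. Now apply Step 1 and 2-out-of-3 to the square formed by the cases $Q=\partial$ and $Q=\Phi_0$.

*Step 3: the specialization map of $X^1_\partial$ is an equivalence.* We prove this for every $X^1_Q$ with $Q\subseteq\partial$. For $Q=\emptyset$ both sides vanish. For $Q={\downarrow}p$, the space $|y(p)|$ is contractible and $B_p$ is acyclic, so the claim follows from the behavior of $\rho$ on $H_0$. For a union, naturality of $\rho$ gives a map of pushout squares of chain complexes.

Finally, naturality of $\rho$ along $X^1_\partial\to\Gamma_k(\Lambda,1)$ gives a commutative square
$$\begin{array}{ccc}H_{d-1}\big(|(X^1_\partial)_c|\big)&\xrightarrow{\ \cong\ }&H_{d-1}\big((X^1_\partial)_o\big)\\ \downarrow&&\downarrow{\scriptstyle\cong}\\ H_{d-1}\big(|y(\Lambda)|\big)&\longrightarrow&H_{d-1}(B_\Lambda).\end{array}$$
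The lower left group is $0$. The lower right group is $H_{d-1}(S^{d-1})=\mathbb Z$. This is a contradiction. ∎

## 7 Incompleteness

We now let $k$ vary, writing $\Phi_k$ for the poset $\Phi$ of §5, and set $\mathcal C=\prod_{\mathcal U}\mathcal C_k$.

**Proposition 25.** *The ∞-category $\mathcal C$ is an elementary ∞-topos. Its 0-truncated objects form an ultraproduct of toposes of presheaves on finite posets. Every object of $\mathcal C$ whose support is terminal has a global element.*

*Proof.* In each dimension, $\mathcal S_k$ agrees with $\mathcal S$ for almost all $k$, so $\prod_{\mathcal U}\mathcal S_k\cong\prod_{\mathcal U}\mathcal S$. Thus $\mathcal C$ is the gluing of the functor
$$F\colon\prod\nolimits_{\mathcal U}\mathcal S\to\prod\nolimits_{\mathcal U}\mathrm{PSh}(\Phi_k)$$
induced by the $F_k$. By Proposition 23(a), each $F_k$ preserves the terminal object, pullback squares of spaces, and $j$-small maps. So does $F$, and Proposition 4 applies.

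An object is 0-truncated when both of its parts are. For a set $E$, Proposition 23(b) identifies $F_k(E)$ with the constant presheaf $E$. So the 0-truncated objects are the germs of presheaves of sets on $\Phi_k$ with a least element adjoined.

Supports are computed componentwise. If $Z$ has terminal support, then $Z_c(\infty)$ is nonempty for almost all $k$. Since $F_k(E)(\infty)\simeq E$, a point of $Z_c(\infty)$ determines a global element of $Z$. ∎

We interpret type theory in $\mathcal C$ by Theorem 15. A global element of $\mathbb N$ is a germ of natural numbers. By uniqueness of recursion, primitive recursive functions act on germs factorwise. So any germ $D=(D_k)$ of finite posets is a finite poset in the model.

**Lemma 26.** *The space of global elements of $\mathsf{Diag}(D)$ is the ultraproduct of the spaces of 3-diagrams on $D_k$ in $\mathcal C_k$ with $0$-small values. This identification is compatible with restriction along embeddings of posets. A family of squares of such a diagram, indexed by a germ of finite sets, consists of pushouts in the model exactly when, for almost all $k$, all of its members are pushouts in both parts.*

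*Proof.* A germ $I=(I_k)$ of finite sets gives an object of $\mathcal C$ with both parts $I$. We claim that taking fibers is an equivalence
$$\mathcal C_{/I}\simeq\prod\nolimits_{\mathcal U}\mathcal C_k^{\,I_k}.\tag{3}$$
The corresponding statements hold for the domain and codomain of $F$. The slice $\mathcal C_{/I}$ is the gluing of the functor that $F$ induces between their slices. Each $F_k$ preserves the pullback squares defining the fibers over the points of $I_k$, so this functor is the one given by applying $F_k$ to each fiber. This proves (3).

Both spaces in the lemma are built in four stages. At stage $i\le3$ one chooses, for each chain $a_0<\dots<a_i$, a filler for a given boundary: an object, a map, a homotopy, or a homotopy between homotopies. In the model this choice is made in the slice over the set of such chains. By (3), it amounts to a germ of families of choices in the $\mathcal C_k$.

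The last assertion also follows from (3), since pushouts in $\mathcal C$ are componentwise. ∎

*Proof of Theorem 1.* The first assertion is Proposition 8. For the others, it suffices to show that $\mathsf{FC}$ is not provable in $\mathbb T_\Psi$.

A derivation would use only finitely many levels, so we may interpret it in a model given by Theorem 15 for $\mathcal C$. The axioms of Definition 2(c) hold there. They are statements of the internal logic of the topos of 0-truncated objects, and by Proposition 25 this topos is an ultraproduct of toposes that satisfy them.

By Lemma 26, the germs of $P_k$ and $\Gamma_k$ give a finite poset $P$ and an element $\Gamma:\mathsf{Diag}(P)$. Its values are 1-types, because both of their parts are 1-truncated. The derivation of $\mathsf{FC}$ thus gives an element of $\|\mathsf{Colim}(\Gamma)\|$.

The support of $\mathsf{Colim}(\Gamma)$ is a subterminal object, hence a proposition of the model. Eliminating the truncation into it shows that it is terminal. By Proposition 25, $\mathsf{Colim}(\Gamma)$ has a global element. By Lemma 26, for almost all $k$ the diagram $\Gamma_k$ then has a colimit system in $\mathcal C_k$. This contradicts Proposition 24. ∎

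The same argument applies to ∞-toposes as such. Every finite diagram in $\mathcal C$ has a colimit, but $\mathcal C$ contains an *internally* finite diagram of groupoids that has none. In particular, $\mathcal C$ is not elementarily equivalent, in the language of HoTT, to any Grothendieck ∞-topos or ultraproduct of such.

Our model does not satisfy excluded middle, so Theorem 1 says nothing about classical extensions of HoTT. We also treat only opaque cubical type theories. The conservativity of strict over opaque theories that Cavallo and Sattler hope for [7, §1.1.1] would carry the unprovability of $\mathsf{FC}$ over to the strict theories.
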